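\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bT}{\mathbb T}
\newcommand{\HH}{\mathbf H}
\newcommand{\II}{\mathbf I}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\st}{\mathsf t}
\newcommand{\sv}{\mathsf v}

\begin{document}

\title[Sharp restriction in all fractal dimensions]
{Sharp $L^2$-based Fourier restriction in $\R^3$ in all fractal dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be the extension operator of a smooth compact surface
$S\subset\R^3$ with a strictly positive second fundamental form, and let $H$
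be a weight whose integral over every ball of radius $R\ge1$ is
$O(R^\alpha)$. We prove that $E$ maps $L^2(S)$ to $L^q(\R^3,Hdx)$ for
$q>6\alpha/(\alpha+2)$ if $1\le\alpha\le2$, and for $q>\alpha+1$ if
$2\le\alpha\le3$. For the paraboloid both ranges are sharp up to the
endpoint, so the optimal exponent is now known for every $\alpha$. This
improves Shayya's theorem in three dimensions, and contains the recent sharp
weighted $L^2$ estimate of Zhao and Zhao. The proof uses entropy
inequalities, a commutator argument, and Mann's theorem on sumsets.
\end{abstract}

\maketitle

\section{Introduction}

Consider a smooth compact hypersurface $S\subset\R^n$ whose second
fundamental form is strictly positive. Its surface measure is denoted by
$\sigma$, and its extension operator by
\[
Ef(x)=\int_S e^{-2\pi i x\cdot\xi}f(\xi)\,d\sigma(\xi).
\]
For $0<\alpha\le n$ and measurable $H:\R^n\to[0,1]$, put
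\[
A_\alpha(H)=\sup_{x_0\in\R^n,\ R\ge1}R^{-\alpha}\int_{B(x_0,R)}H(x)\,dx .
\]
Following Shayya \cite{Sh}, we call $H$ a {\it weight of dimension} $\alpha$
if this is finite. We write $Q(\alpha)$ for the infimum of the exponents $q$
such that
\begin{equation}\label{main}
\int_{\R^n}|Ef(x)|^qH(x)\,dx\lesssim A_\alpha(H)\|f\|_{L^2(S)}^q
\end{equation}
uniformly in $f$ and $H$.

The main restriction theorem of \cite{Sh} (Theorem 2.1 there) is sharp in
the plane. In $\R^3$ it gives
\[
Q(\alpha)\le\begin{cases}
2&\text{if }0<\alpha\le1,\\
2\alpha&\text{if }1\le\alpha\le3/2,\\
5-3/\alpha&\text{if }3/2\le\alpha\le2,
\end{cases}
\]
and \cite[Proposition 6.2]{Sh} treats $q>2(9-\alpha)/(6-\alpha)$ when
$2<\alpha<3$. Only the first of these exponents is optimal. In this paper we
find the optimal exponent in $\R^3$ for all $\alpha$.

Two examples from \cite[Section 3]{Sh} show the size of the gain. The
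characteristic function of
$\Omega=\{(\bar x,x_3)\in\R^3:|x_3|\le|\bar x|^{-1/2}\}$ is a weight of
dimension $3/2$. The bound $\|Ef\|_{L^q(\Omega)}\lesssim\|f\|_{L^2(S)}$ is
obtained in \cite{Sh} for $q>3$, and here for $q>18/7$. On the unit
neighborhood of an algebraic surface, the range $q>7/2$ becomes $q>3$.

\section{Results and methodology}

From now on $n=3$. The other results that we know of on this problem are
local: one integrates over $B(0,R)$ and allows a factor $R^\epsilon$. Du,
Guth, Ou, Wang, Wilson and Zhang \cite{DGOWWZ}, building on \cite{DGL},
proved the local form of (\ref{main}) for $q=3$ and $\alpha\le2$. From this,
\cite[Subsection 3.3]{Sh} derives local estimates for $q>3\alpha/2$ when
$\alpha>2$.

For $q=2$ and $\alpha>1$ a power of $R$ must be lost. Du and Zhang \cite{DZ}
showed that $R^{\alpha/3+\epsilon}$ suffices. For the paraboloid and
$1\le\alpha\le2$, Zhao and Zhao \cite{ZZ} recently obtained the sharp loss
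$R^{2(\alpha-1)/3+\epsilon}$, matching an example of Du \cite{Du}. Their
bound in $L^q$ \cite[Theorem 1.4]{ZZ} still loses a power of $R$ for each
$q<3$ when $1<\alpha<2$. As they record, Du \cite{DuICM} expected some $q<3$
to be admissible for $3/2<\alpha<2$, and her example forces
$q\ge6\alpha/(\alpha+2)$. We show that this necessary condition is, up to
the endpoint, sufficient, even for the global estimate. Put
\[
q(\alpha)=\begin{cases}
2&\text{if }0<\alpha\le1,\\
6\alpha/(\alpha+2)&\text{if }1\le\alpha\le2,\\
\alpha+1&\text{if }2\le\alpha\le3.
\end{cases}
\]

\begin{thm}\label{thm1}
Suppose $S$ is a smooth compact surface in $\R^3$ with a strictly positive
second fundamental form, $0<\alpha\le3$, and $q>q(\alpha)$. Then
\[
\int_{\R^3}|Ef(x)|^qH(x)\,dx\lesssim A_\alpha(H)\|f\|_{L^2(S)}^q
\]
for all $f\in L^2(S)$ and all weights $H$ of dimension $\alpha$.
\end{thm}

Known examples then give the following.

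\begin{thm}\label{thm2}
If $S=\{(\xi,|\xi|^2):|\xi|\le1\}$, then $Q(\alpha)=q(\alpha)$ for all
$0<\alpha\le3$. For $\alpha\le1$ and for $\alpha\ge2$, the same is true of
every surface in Theorem \ref{thm1}.
\end{thm}

H\"older's inequality turns Theorem \ref{thm1} into a local estimate for the
smaller exponents.

\begin{coro}\label{cor}
Let $S$ be as in Theorem \ref{thm1}, $1\le\alpha\le2$, and
$0<p\le q(\alpha)$. Then, for $\epsilon>0$ and $R\ge1$,
\[
\|Ef\|_{L^p(B(0,R),Hdx)}\le C_\epsilon
R^{\frac\alpha p-\frac{\alpha+2}6+\epsilon}A_\alpha(H)^{1/p}\|f\|_{L^2(S)}.
\]
\end{coro}

At $p=2$ this is the estimate of \cite{ZZ}, now for all of these surfaces,
including the sphere. For $2<p<3$, Theorem \ref{thm1} and the corollary
close the gap in \cite[Theorem 1.4]{ZZ}. We do not treat the endpoint
$q=q(\alpha)$, and we do not know whether $q(\alpha)$ is optimal for the
sphere when $1<\alpha<2$. We also prove nothing for $n\ge4$: our coloring of
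directions and our final optimization are specific to $\R^3$.

The proof models a nearly extremal function by a random point and a random
line through it. It then bounds the entropy of the point from below, one
scale at a time. Orthogonality forces the time coordinate to branch at many
scales. If time branches at scale $r$ and the direction of the line branches
at angle $\theta$, then at scale $r\theta$ the point is equidistributed in
the direction of that branching. On a logarithmic scale this produces a
sumset, which we estimate by Mann's theorem.

Several parts of this scheme appear in \cite{ZZ}: paths of wave packets,
time branching from Plancherel's theorem, a telescoping comparison of tubes
of equal width, and an addition theorem of Mann type. There the
equidistribution comes from the Furstenberg set theorem of Ren and Wang
\cite{RW}, and refined decoupling is also used. We use neither. Our
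substitute, Lemma \ref{sat}, is a finitary form of the commutator argument
in the high entropy method of Einsiedler and Katok \cite{EK}. The use of
local entropy to measure equidistribution is in the spirit of Hochman
\cite{Ho}.

The main additional difficulty for $q>2$ is the following. In the $L^2$
problem one may work at a radius where the energy has just been growing at
the extremal rate. In the $L^q$ problem one may not, because slower growth
at the largest scales also counts. We handle this by splitting the
directions into two colors, estimating each color at its own radius, and
applying the dimension condition at an intermediate radius.

Section 3 reduces Theorem \ref{thm1} to a local estimate. Sections 4, 5 and
6 supply the analytic, entropic and additive ingredients. Section 7 combines
them, and Section 8 proves Theorem \ref{thm2}.

\section{Reduction to a local estimate}

Since $A_\alpha(H)$ is non-increasing in $\alpha$ and $q(\alpha)$ is
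continuous, we may assume $1<\alpha\le3$. Put
\[
\Gamma=\frac{q(\alpha)}{q(\alpha)-2}
=\min\Big[\frac{3\alpha}{2(\alpha-1)},\frac{\alpha+1}{\alpha-1}\Big].
\]

\begin{prop}\label{local}
Suppose $R\ge1$, and $X\subset B(0,R)$ is a finite set with at most
$C_0r^\alpha$ points in each ball of radius $r\ge1$. Then, for every
$\epsilon>0$,
\[
\sum_{z\in X}|Ef(z)|^2\le C_{\epsilon,C_0}R^\epsilon(\#X)^{1/\Gamma}
\|f\|_{L^2(S)}^2 .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm1}, given Proposition \ref{local}]
Let $\|f\|_2=1$ and $0<\lambda\lesssim1$. The set $\{|Ef|>\lambda\}$ is
bounded, since $Ef$ is Lipschitz and lies in $L^4$. Pick one of its points
in each unit dyadic cube that meets it. Let $X$ be a maximal subset of these
points such that $\#(X\cap D)\le r^\alpha$ for all dyadic cubes $D$ of side
$r\ge1$. By maximality, the level set is covered by dyadic cubes with
$r^\alpha\le2\#(X\cap D)$. Summing over the maximal such cubes gives
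\[
\int_{\{|Ef|>\lambda\}}H\,dx\lesssim A_\alpha(H)\,\#X .
\]

We bound $\#X$ by the argument of Tomas \cite{To} and Bourgain \cite{Bo}.
Enlarge $S$ slightly, and let $\varphi\ge0$ be a smooth cutoff on the larger
surface that equals $1$ on $S$. Then
$|\widehat{\varphi\,d\sigma}(z)|\lesssim|z|^{-1}$. Let $R=C\lambda^{-2}$
with $C$ large. A subset $X'$ with $\#X'\ge\#X/8$ lies in a family of
$R$-separated cubes of side $R$. For suitable unimodular $c_z$,
\[
\lambda^2(\#X')^2\le\int\Big|\sum_{z\in X'}c_ze^{-2\pi iz\cdot\xi}\Big|^2
\varphi\,d\sigma\lesssim R^\epsilon(\#X)^{1+1/\Gamma}+R^{-1}(\#X')^2 .
\]
Here we used the dual of Proposition \ref{local} within each cube, and the
decay between different cubes. The last term can be absorbed. Since
$\Gamma/(\Gamma-1)=q(\alpha)/2$, we get
$\#X\lesssim\lambda^{-(1+\epsilon)q(\alpha)}$. Summing over dyadic $\lambda$
proves the theorem.
\end{proof}

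We prove Proposition \ref{local} by contradiction, so suppose it fails. For
a large integer $J$ put
\[
K_0=2^J,\qquad K=K_0^J .
\]
{\it From now on, logarithms and entropies are in base $K$.} Cut $S$ into
small pieces, depending on $K$, and normalize each by an affine map. We find
$\epsilon_0>0$ such that, for every $J$, there are arbitrarily large
integers $N$ for which the following holds. The operator is
\[
Ef(x,t)=\int_{[0,1)^2}e^{2\pi i(x\cdot\xi+t\phi(\xi))}f(\xi)\,d\xi,
\qquad |D^2\phi-I|\le K^{-2},\quad|\nabla\phi|\le2,
\]
and there are $f$ with $\|f\|_2=1$ and $X\subset B(0,K^{2N})$, with
$O_K(r^\alpha)$ points in each ball of radius $r\ge1$, such that
\begin{equation}\label{false}
\log\sum_{z\in X}|Ef(z)|^2\ge2N\epsilon_0+\Gamma^{-1}\log\#X .
\end{equation}
For each $J$ we fix such data, with $N$ sufficiently large in terms of $K$.
The notation $o(1)$ and $o(N)$ refers to $J\to\infty$, and is uniform in all
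scale indices. Implicit constants do not depend on $J$.

\section{A random path of wave packets}

For $0\le i\le N$, a {\it cap} of level $i$ is a square $\theta$ in the
partition of $[0,1)^2$ into squares of side $K^{-i}$. Let $\xi_\theta$ be
its center, $v_\theta=-\nabla\phi(\xi_\theta)$, and
\[
\Lambda_\theta(x,t)=\big(K^{-i}(x-tv_\theta),K^{-2i}t\big).
\]
Fix $\chi\in C_0^\infty(\R^3)$ whose integer translates sum to $1$. A
{\it tile} of level $i$ is a pair $T=(\theta,\mathbf n)$ with
$\mathbf n=(\bar n,n_3)\in\Z^2\times\Z$. We put
$\chi_T(z)=\chi(\Lambda_\theta z-\mathbf n)$, and also write $T$ for the
support of $\chi_T$. Its center is $\Lambda_\theta^{-1}\mathbf n$.

A {\it slice} consists of the $K^2$ tiles with given $\theta$, $n_3$ and
$\lfloor\bar n/K\rfloor$. A tile of level $i+1$ is a {\it parent} of a slice
of level $i$, and of each tile in the slice, if its cap lies in the cap of
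the slice and it meets some tile of the slice. A slice has $O(1)$ parents
with a given cap, and a tile is a parent of $O(K^2)$ slices. A {\it path} is
a sequence $(T_0,\dots,T_N)$ in which $T_{i+1}$ is a parent of $T_i$.

If $\theta'\subset\theta$ are caps of consecutive levels, then
$\Lambda_{\theta'}\Lambda_\theta^{-1}$ has norm $O(1/K)$ and determinant
$K^{-4}$. By induction, along any path $T_0$ lies in a bounded dilate of
every $T_i$.

Suppose we are given a non-empty set of parents of a slice of level $i$ with
cap $\theta$. Consider the points
$\bar\omega_{\theta'}=K^i(\xi_{\theta'}-\xi_\theta)$, where $\theta'$ runs
over their caps. The set has {\it type} $0$ if these points have diameter at
most $K_0/K$. Otherwise fix two of them at maximal distance, and let $e$ be
the direction of the line through them. The type is $1$ if all the points
are within $K_0/K$ of this line, and $2$ if not.

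We divide any set of tiles of the slice into {\it fibers}. In type $0$ the
whole set is one fiber. In type $1$ a fiber consists of the tiles with a
given value of $\lfloor\bar n\cdot e\rfloor$. In type $2$ each tile is a
fiber.

We write $\HH$ for Shannon entropy and $\II$ for mutual information.

\begin{lemma}\label{path}
There are a random path $(T_0,\dots,T_N)$ and, for $0\le i<N$, non-random
$k_i\in\{0,1,2\}$, unit vectors $e_i$, and numbers
$1\le M_i\lesssim K^2$, $1\le F_i\lesssim K^{2-k_i}$, with the following
properties. Let $Q_i$ and $\Phi_i$ be the slice and the fiber of $T_i$.

{\rm (i)} $T_0$ meets $X$, and the path is a Markov chain. Given $T_i$, the
tile $T_{i+1}$ is uniformly distributed on a set of parents which depends
only on $Q_i$ and has type $k_i$. If $k_i=1$, the direction of this set is
within $1/K_0$ of $e_i$.

{\rm (ii)} Given $T_{i+1}$, the slice $Q_i$ takes at most $2M_i$ values.
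Moreover,
\[
\HH(Q_i\mid T_{i+1})\ge\log M_i-\delta_i,\qquad
\HH(T_i\mid\Phi_i,T_{i+1})\ge\log F_i-\delta_i,
\]
where $\delta_i\ge0$ and $\sum\delta_i\lesssim NJ^{-1/2}$.

{\rm (iii)} If $2g_i=\log(M_iF_i)+k_i-2$, then
\[
\log\sum_{z\in X}|Ef(z)|^2\le2\sum_{i<N}g_i+o(N).
\]
\end{lemma}

\begin{proof}
A {\it system} $\cS$ is a choice of a finite set $\bT_i$ of tiles at each
level. Let $p(\cS)$ be the number of its paths. Let $\chi_\theta$ be the sum
of $\chi_T$ over its tiles with cap $\theta$. Define
$u_\theta=\chi_\theta E(f1_\theta)$ at level $N$, and
$u_\theta=\chi_\theta\sum_{\theta'}u_{\theta'}$ at lower levels, the sum
being over the caps $\theta'\subset\theta$ of the next level. Write
\[
u_\theta(z)=e^{2\pi iz\cdot(\xi_\theta,\phi(\xi_\theta))}
a_\theta(\Lambda_\theta z),
\]
and let $\|\cS\|$ be the Sobolev norm $\|a_\theta\|_{W^{6,2}}$ for the cap
of level $0$. If we split one $\bT_i$ into classes, then $\|\cS\|$ is at
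most the sum of the norms of the resulting systems.

Let $\cS_0$ consist of the tiles of level $0$ that meet $X$, their parents,
the parents of these, and so on. Its function of level $0$ equals $Ef$ on
$X$. Hence $\sum_X|Ef|^2\lesssim_K\|\cS_0\|^2$. Also
$p(\cS_0)\le K^{O(N)}$.

{\it Selection.} Among the subsystems of $\cS_0$ with at least one path, let
$\cS_1$ maximize $\|\cS\|/p(\cS)^{1/\sqrt J}$. We now make two rounds of
splittings, each time keeping the class of largest norm.

In the first round $i$ runs from $0$ up to $N-1$. We split $\bT_i$ by the
dyadic size $W_i$ of its intersection with the slice of a given tile. We
then split $\bT_{i+1}$ by the dyadic number $M_i$ of occupied slices of
which a tile is a parent. The resulting system $\cS_2$ satisfies
\[
p(\cS_1)\ge p(\cS_2)\ge\#\bT_N\prod_iW_iM_i .
\]

In the second round $i$ runs from $N-1$ down to $0$. We split $\bT_i$ by the
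dyadic number of retained parents of a tile, by their type $k_i$, by their
direction up to an error $1/K_0$, and by the dyadic size $F_i$ of the fiber
containing the tile. Call the result $\cS_3$.

Together the two rounds lose at most a factor $K_0^{O(N)}=K^{O(N/J)}$ in
norm. By the choice of $\cS_1$,
\[
\|\cS_3\|\ge K^{-o(N)}\|\cS_0\|,\qquad
p(\cS_3)\ge K^{-O(N/\sqrt J)}p(\cS_1).
\]

{\it The random path.} In $\cS_3$, choose $T_0$ uniformly, and then each
$T_{i+1}$ uniformly among the retained parents of $T_i$. This gives (i).
Each path has probability at most $2^N/p(\cS_3)$. Since
$\HH(T_N)\le\log\#\bT_N$, it follows that
\[
\sum_i\HH(T_i\mid T_{i+1})\ge\sum_i\log(W_iM_i)-O(N/\sqrt J).
\]
The $i$th term on the left is
\[
\HH(Q_i\mid T_{i+1})+\HH(\Phi_i\mid Q_i,T_{i+1})
+\HH(T_i\mid\Phi_i,T_{i+1}).
\]
These three terms are at most $\log 2M_i$, $\log(2W_i/F_i)$ and $\log 2F_i$.
This proves (ii).

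{\it The norm of $\cS_3$.} We claim that, for a cap $\theta$ of level $i<N$,
\begin{equation}\label{step}
\|a_\theta\|_{W^{6,2}}^2\lesssim K_0^2M_iF_iK^{k_i}
\sum_{\theta'\subset\theta}\|a_{\theta'}\|_{W^{6,2}}^2 .
\end{equation}
Indeed, $a_\theta(\zeta)$ is a cutoff with bounded derivatives times
\[
\sum_{\theta'}e^{2\pi i\zeta\cdot\omega_{\theta'}}
a_{\theta'}(\Lambda_{\theta'}\Lambda_\theta^{-1}\zeta),
\qquad\omega_{\theta'}=(\bar\omega_{\theta'},O(1)).
\]
Differentiate at most six times. A term in which three or more derivatives
fall on $a_{\theta'}$ carries a factor $O(K^{-3})$. By Cauchy--Schwarz it
contributes at most a constant times
$K^2K^{-6}K^4\sum\|a_{\theta'}\|_{W^{6,2}}^2$, which is acceptable.

For the other terms, let $Y$ be the union of the retained tiles of one
slice, in the coordinates $\zeta$. Only the caps of retained parents
contribute on $Y$. For constants $c_{\theta'}$ indexed by these caps,
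\begin{equation}\label{const}
\int_Y\Big|\sum c_{\theta'}e^{2\pi i\zeta\cdot\omega_{\theta'}}\Big|^2d\zeta
\lesssim K_0^2F_iK^{k_i}\sum|c_{\theta'}|^2 .
\end{equation}
In type $2$ this is Parseval's identity for fixed $\zeta_3$. In type $0$ it
holds because there are $O(K_0^2)$ terms and $|Y|\lesssim F_i$. In type $1$,
each line in the spatial direction $e^\perp$ meets $Y$ in length $O(F_i)$.
After a modulation, the frequencies in that direction are $O(K_0/K)$. So the
supremum of the squared modulus on such a segment of length $O(K)$ is
bounded by averages, over the segment, of two squared sums of the same form
with coefficients $O(K_0|c_{\theta'}|)$. Parseval's identity then gives
(\ref{const}).

For variable coefficients $c_{\theta'}(\zeta)$, bound the sum by
$\sup_y|\sum c_{\theta'}(y)e^{2\pi i\zeta\cdot\omega_{\theta'}}|$, where $y$
ranges over a cube of side $O(K)$ containing $Y$. Apply the embedding
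$W^{2,2}\subset L^\infty$ in the variable $y/K$, and then (\ref{const}). For
our terms this gives (\ref{const}) with $|c_{\theta'}|$ replaced by the
$C^4$ norm of $a_{\theta'}$ on a bounded neighborhood of the parent. Each
parent serves at most $2M_i$ slices, and $W^{6,2}\subset C^4$ locally.
Summing over the slices proves (\ref{step}).

The tiles of level $N$ lie in $|t|\lesssim K^{2N}$, so Plancherel's theorem
gives $\sum_\theta\|a_\theta\|_{W^{6,2}}^2\lesssim K^{-2N}$ at that level.
Since $M_iF_iK^{k_i}=K^{2g_i+2}$, iterating (\ref{step}) proves (iii).
\end{proof}

\section{Entropy inequalities}

Let $z=(x,t)$ be the center of $T_0$ and $\theta_i$ the cap of $T_i$, with
$\theta_i=\theta_N$ for $i>N$. Put $v_i=v_{\theta_i}$ and $p_i=x-tv_i$. We
write $[y]_s$ for the cell containing $y$ in the $K$-adic grid of side
$K^s$, and $t^b$ for the left endpoint of $[t]_b$.

We write $U\prec V$ if $V$ determines $U$ up to $O(1)$ possibilities. In
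that case $\HH(U\mid V)=O(J^{-2})$. For example, $T_i$ and
$(\theta_i,[t]_{2i},[p_i]_i)$ determine each other in this sense. We will
repeatedly use that $|v_{i'}-v_i|\lesssim K^{-i}$ for $i'\ge i$.

\subsection{Approximate independence}
Fix $c=300$. We call $(i,s)$ a {\it pair} if $0\le i\le s\le2N-i$. Define
\begin{align*}
P_{i,s}&=\big(\theta_i,[t]_{s+i},[p_i]_{s+c}\big),\\
L_{i,s}&=\big(\theta_i,[t]_{s+i},[x-(t-t^{s+i})v_N]_{s+c}\big),\\
\Xi_{i,s}&=\big(P_{i,s},[x-(t-t^{s+i})v_i]_{s+c}\big).
\end{align*}
These are three versions of the same box. The variable $P^+=P_{i,s-2c}$
refines $P=P_{i,s}$ by locating the point more precisely. The variable
$L^+=L_{i+2c,s-2c}$ refines $L=L_{i,s}$ by locating the line more precisely.
A pair is {\it regular} if, with $\Xi=\Xi_{i,s}$,
\begin{equation}\label{reg}
\II(\theta_{i+c};P^+\mid\Xi)+\II([t]_{s+i-c};L^+\mid\Xi)\le K^{-c/4}.
\end{equation}

\begin{lemma}\label{regular}
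After a translation of the spatial grids, all but $O(K^{-c/4}N^2)$ pairs are
regular.
\end{lemma}

\begin{proof}
For fixed $i$, the quantities
$\II(\theta_{i+c};P^+\mid P)=\HH(\theta_{i+c}\mid P_{i,s})
-\HH(\theta_{i+c}\mid P_{i,s-2c})$ telescope in $s$, and their sum is
$O(1)$. For fixed $s+i$, the quantities $\II([t]_{s+i-c};L^+\mid L)$
telescope in $i$ in the same way. So both have average $O(1/N)$ over all
pairs.

If $V$ is a function of $V^+$, the chain rule gives
\[
\II(U;V^+\mid\Xi)\le\II(U;V^+\mid V)+\HH(V\mid\Xi)+\HH(\Xi\mid V^+).
\]
Take $V=P$ or $V=L$. Then $V\prec\Xi\prec V^+$. Both determinations are
exact unless one of the three spatial vectors in the definitions is within
$O(K^s)$ of a line of the grid of side $K^{s+c}$. Averaged over translations
of the grids, this event has probability $O(K^{-c})$. By Fano's inequality,
the last two entropies are $O(K^{-c/2})$ on average. Choose a translation
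for which the average over pairs is this small, and apply Markov's
inequality.
\end{proof}

By averaging, choose two perpendicular lines in $\R^2$ such that only
$O(N/J)$ levels with $k_i=1$ have $e_i$ within angle $1/J$ of either line.
These lines divide the other unoriented directions into two arcs, which we
call {\it colors} $1$ and $2$. Perpendicular directions have different
colors.

Call a level $i<N$ {\it exceptional} if it is one of those $O(N/J)$ levels,
or $\delta_i>J^{-1/4}$, or more than $N/J$ pairs $(i,s)$ are not regular.
There are $o(N)$ exceptional levels.

For $j=1,2$, let $\cA_j$ be the set of non-exceptional levels $i$ such that
$k_i=2$, or $k_i=1$ and $e_i$ has color $j$. Let $i_j=\min(\cA_j\cup\{N\})$.
We name the colors so that $i_1\le i_2$.

Let $\cB$ consist of the integers $2l+2$ and $2l+3$, where $l$ runs over the
non-exceptional levels with $\log M_l\ge J^{-1/8}$. Since
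$2g_l\le\log M_l+o(1)\le2+o(1)$,
\begin{equation}\label{Bcount}
\#\big(\cB\cap(2l,2l']\big)\ge2\sum_{l\le i<l'}g_i-o(N)
\qquad(0\le l\le l'\le N).
\end{equation}

\subsection{Branching in time}
A value of $\Xi_{i,s}$ is {\it spread} if, given that value, no interval of
length $K^{s+i-5}$ contains $t$ with probability greater than $1-1/K$. Let
$\beta(i,s)$ be the probability that $\Xi_{i,s}$ is spread.

\begin{lemma}\label{time}
For every pair, $\HH([t]_{s+i-1}\mid\Xi_{i,s})\le\beta(i,s)+o(1)$. If
$s+i\in\cB+\{0,1,2\}$, then $\beta(i,s)=1-o(1)$.
\end{lemma}

\begin{proof}
Given a value that is not spread, $[t]_{s+i-5}$ has entropy $O(J^{-2})$.
This proves the first claim.

For the second, there is a level $l$ as in the definition of $\cB$ with
$2l+2\le s+i\le2l+5$. Then $s\ge l+1$, so
$\Xi\prec(T_{l+1},\theta_N)$. By the Markov property and Lemma \ref{path},
\[
\HH(Q_l\mid T_{l+1},\Xi)\ge\log M_l-O(J^{-1/4}).
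\]
On the other hand, $Q_l\prec(T_{l+1},[t]_{s+i-5})$, and $Q_l$ takes at most
$2M_l$ values given $T_{l+1}$. So the left side is at most
$\beta(i,s)\log M_l+O(J^{-2})$. Now use $\log M_l\ge J^{-1/8}$.
\end{proof}

\subsection{Equidistribution in space}
Fix an even integer $b\le2N$, and put
\[
b_i(s)=\min[s+i,2s,b].
\]
Given a unit vector $e$, start with a grid of squares of side $K^{s+1}$ with
axes $e,e^\perp$. Subdivide $2J$ times by the factor $K_0$, alternately in
the $e^\perp$ coordinate and the $e$ coordinate, beginning with $e^\perp$.
Let $Y_i^l$, $0\le l\le2J$, be the cell containing $p_i$ after $l$
subdivisions, and put
\[
h_i(l)=\HH\big(Y_i^{l+1}\mid Y_i^l,\theta_i,[t]_{b_i(s)}\big).
\]
Let $h_i^1(e,s)$ be the sum of $h_i(l)$ over the $J$ subdivisions of the $e$
coordinate, and $h_i^2(e,s)$ the sum over the other $J$. Angles below are
angles between lines.

\begin{lemma}\label{sat}
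Let $(i,s)$ be a regular pair with $i<N$ and $s+i\le b$.

{\rm (i)} If $k_i=2$, or $k_i=1$ and $e=e_i$, then
$h_i^1(e,s)\ge\beta(i,s)-o(1)$.

{\rm (ii)} If $k_i=2$, or $k_i=1$ and $\angle(e,e_i)\ge1/J$, then
$h_i^2(e,s)\ge\beta(i,s)-o(1)$.
\end{lemma}

\begin{proof}
Use the rescaled variables
\[
p=K^{-s}p_i,\qquad \st=K^{-s-i}(t^{s+i-c}-t^{s+i}),\qquad
\sv=K^i(v_{i+c}-v_i).
\]
Both $\st$ and $\sv$ are bounded. The variable $P^+$ determines $\st$, and
determines $p$ up to an error $O(K^{-c})$. The variable $L^+$ determines
$\sv$, and determines $p-\st\sv$ up to an error $O(K^{-c})$.

Condition on $\Xi$. Let $\mu_\st$ be the law of $p$ given $\st$, and
$\lambda_\sv$ the law of $p-\st\sv$ given $\sv$. Let $\|\cdot\|$ be the norm
on measures dual to the bounded Lipschitz functions, and let $S_w$ denote
translation by $w$. By (\ref{reg}) and Pinsker's inequality, the following
hold up to an expected error $O(K^{-c/9})$: the variables $\st,\sv$ are
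independent, the law of $p$ given both is $\mu_\st$, and the law of
$p-\st\sv$ given both is $\lambda_\sv$.

Hence, if $\st,\st',\sv,\sv'$ are sampled independently given $\Xi$, then
$\|\mu_\st-S_{\st\sv}\lambda_\sv\|$ has expectation $O(K^{-c/9})$. Apply
this four times, along the cycle
$\mu_\st,\lambda_\sv,\mu_{\st'},\lambda_{\sv'},\mu_\st$. We obtain
\begin{equation}\label{comm}
\mathbb E\,\|S_w\mu_\st-\mu_\st\|\lesssim K^{-c/9},\qquad
w=(\st-\st')(\sv-\sv').
\end{equation}

Next we find useful values of $w$. Each slice $Q_i$ comes with $k_i+1$ caps
that witness its type: the two at maximal distance and, in type $2$, a third
one far from their line. Since $\Xi$ is a function of $(T_0,\dots,T_i)$ and
there are at most $K^6$ such tuples, there is one tuple each of whose caps
equals $\theta_{i+1}$ with probability $\gtrsim K^{-8}$ given $\Xi$. If
$\sv,\sv'$ come from caps $\theta',\theta''$, then
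$\sv-\sv'=\bar\omega_{\theta''}-\bar\omega_{\theta'}+O(1/K)$, because
$D^2\phi$ is close to $I$. If $\Xi$ is spread, then for each $\st$ we have
$|\st-\st'|\ge K^{-6}$ with probability at least $1/K$.

So for each spread $\Xi$ and each $\st$ we can choose bounded vectors $w$ as
follows. If $k_i=1$, we choose one, with $|w|\ge K^{-7}$ and
$\angle(w,e_i)\lesssim1/K_0$. If $k_i=2$, we choose two, spanning a
parallelogram of area at least $K^{-14}$. Each is chosen from an event of
conditional probability $\gtrsim K^{-17}$, so we can make
$\|S_w\mu_\st-\mu_\st\|$ at most $O(K^{17})$ times its conditional
expectation in (\ref{comm}).

Let $u=w/|w|$ if $k_i=1$. If $k_i=2$, let $u=e$ for part (i) and $u=e^\perp$
for part (ii). Each vector $mu$, $1\le m\le K$, is within $O(1)$ of an
integer combination of the chosen vectors with coefficients $O(K^{15})$.
Thus $\mu_\st$ is invariant under these combinations, up to an expected
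error $O(K^{32-c/9})=O(1/K)$.

Fix one of the subdivisions counted in the part under consideration, and fix
$\theta_i$ and $[t]_{s+i}$. Call a new cell {\it heavy} if its conditional
probability within the old cell exceeds $J^2/K_0$. An old cell contains at
most $K_0/J^2$ heavy cells. Let $Z$ be the union of the heavy cells, in the
rescaled coordinates.

In part (i), the old cells are $K_0r\times r$ rectangles and the new cells
are $r\times r$ squares, where $1\le r\le K/K_0$. Also
$\angle(u,e)\lesssim1/K_0$. In part (ii), the old cells are
$K_0r\times K_0r$, the new cells are $K_0r\times r$, and
$\angle(u,e)\gtrsim1/J$. In both cases, a segment of length $K$ in direction
$u$ passes within $O(1)$ of $O(K/(K_0r))$ old cells, and spends length
$O(Jr)$ within $O(1)$ of any new cell. So only a fraction $O(1/J)$ of the
segment is within $O(1)$ of $Z$.

Now average a Lipschitz majorant of $1_Z$ over the $K$ translations above.
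This shows that $\mathbb P(\Xi\text{ is spread and }p\in Z)\lesssim1/J$.
Therefore
\[
h_i(l)\ge\big(\beta(i,s)-O(1/J)\big)\log(K_0/J^2).
\]
Summing over the $J$ subdivisions proves the lemma.
\end{proof}

\begin{lemma}\label{fiber}
Let $s<b/2$ be a non-exceptional level. If $k_s=0$, then
$h_N^1(e,s)+h_N^2(e,s)\ge\log F_s-o(1)$. If $k_s=1$, then
$h_N^1(e,s)\ge\log F_s-o(1)$ when $e=e_s^\perp$, and
$h_N^2(e,s)\ge\log F_s-o(1)$ when $\angle(e,e_s^\perp)\ge1/J$.
\end{lemma}

\begin{proof}
Condition every $h_N(l)$ further on $\Phi_s$; this can only decrease it. We
have $(Y_N^0,[t]_{2s})\prec(\Phi_s,\theta_N)$ and
$T_s\prec(\Phi_s,\theta_N,Y_N^{2J})$. So the new entropies add up to at
least $\HH(T_s\mid\Phi_s,\theta_N)-o(1)$. By the Markov property and Lemma
\ref{path}, this is at least $\log F_s-o(1)$. This settles the case $k_s=0$.

If $k_s=1$, then $(\Phi_s,\theta_N)$ places $p_N$ within $O(K^s)$ of a line
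whose direction is within $1/K_0$ of $e_s^\perp$. When $e=e_s^\perp$, each
subdivision of the $e^\perp$ coordinate therefore has $O(1)$ possible
outcomes. When $\angle(e,e_s^\perp)\ge1/J$, each subdivision of the $e$
coordinate has $O(J)$ possible outcomes. In either case those subdivisions
contribute $o(1)$ in total.
\end{proof}

\subsection{Summing over scales}
Let $\cI$ be a set of levels whose size is bounded independently of $J$. For
$j=1,2$ and $0\le s\le b$, put $c_j(s)=1$ if $s<b/2$ and $s\notin\cA_j$.
Otherwise put
\[
c_j(s)=\max\{\beta(i,s):i\in\cI\cap\cA_j,\ i\le s\le b-i\},
\]
with $\max\emptyset=0$.

\begin{prop}\label{entropy}
We have
\begin{equation}\label{E1}
2\sum_{i<b/2}g_i+\sum_{s<b}\big(c_1(s)+c_2(s)\big)\le\log\#X+o(N).
\end{equation}
If $i_1\le b/2\le s_0\le b$, then also
\begin{equation}\label{E2}
2\sum_{i<b/2}g_i+\sum_{s<s_0}\big(c_1(s)+c_2(s)\big)
\le\alpha s_0+i_1+\sum_{s_0<s\le b-i_1}\beta(i_1,s)+o(N).
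\end{equation}
\end{prop}

\begin{proof}
Add $0$ and $N$ to $\cI$, and let $i^+$ denote the successor of $i$ in
$\cI$. Sums over $i$ below run over $\cI\setminus\{N\}$. Put
\[
D_i(s)=\big(\theta_i,[t]_{b_i(s)},[p_i]_s\big).
\]
This is a function of $(z,\theta_i)$, and it determines $D_i(s+1)$. Define
\[
\tau(s)=\HH\big(D_N(s)\mid D_N(s+1)\big)
+\sum_i\II\big(D_i(s);\theta_{i^+}\mid D_i(s+1)\big).
\]
We will twice use the following fact: given $\theta_{i^+}$ and
$[t]_{b_i(s)}$, the difference $p_i-p_{i^+}$ is known up to $O(K^s)$.

{\it Upper bound for $\sum\tau$.} Let $b/2\le s_0\le b$. By the fact just
stated,
\begin{align*}
\HH(z\mid D_i(s_0))\ge{}&\II(z;\theta_{i^+}\mid D_i(s_0))
+\HH(z\mid D_{i^+}(s_0))\\
&-\HH\big([t]_{b_i(s_0)}\mid D_{i^+}(s_0)\big)-o(1).
\end{align*}
Sum over $i$, and expand by the chain rule along the nested variables
$D_i(s)$. This gives
\[
\sum_{s<s_0}\tau(s)\le\HH(z\mid D_0(s_0))
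+\sum_i\HH\big([t]_{b_i(s_0)}\mid D_{i^+}(s_0)\big)+o(1).
\]
The first term on the right is at most
$\min[\alpha s_0,\log\#X]+o(N)$. The second vanishes if $s_0=b$.

In general, the second term is a sum over $s_0\le d<b$ of entropies
$\HH([t]_d\mid[t]_{d+1},D_{i^+}(s_0))$, where $i^+>d-s_0$. Each is at most
$1$. If $d\ge s_0+i_1$ and $s=d+1-i_1$, then
$\Xi_{i_1,s}\prec([t]_{d+1},D_{i^+}(s_0))$. So Lemma \ref{time} bounds that
entropy by $\beta(i_1,s)+o(1)$. Thus $\sum\tau(s)$ is bounded by the right
sides of (\ref{E1}) and (\ref{E2}), respectively.

{\it Lower bound for $\tau$.} Fix $s$ and $e$. The same fact, and
$b_{i^+}(s)\ge b_i(s)$, give
\[
h_i(l)\le h_{i^+}(l)
+\II\big(Y_i^{l+1};\theta_{i^+}\mid Y_i^l,\theta_i,[t]_{b_i(s)}\big)
+O(J^{-2}).
\]
The mutual informations are non-negative, and their sum over $l$ is at most
$\II(D_i(s);\theta_{i^+}\mid D_i(s+1))+o(1)$. Hence, for any
$i',i''\in\cI$,
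\begin{equation}\label{two}
\tau(s)\ge\HH\big([t]_{b_N(s)}\mid D_N(s+1)\big)
+h_{i'}^1(e,s)+h_{i''}^2(e,s)-o(1).
\end{equation}

Discard the $o(N)$ values of $s$ that are exceptional, or that form an
irregular pair with an element of $\cI\cap(\cA_1\cup\cA_2)$. If $s<b/2$,
then $D_N(s+1)\prec(T_{s+1},\theta_N)$ and $Q_s\prec(T_{s+1},[t]_{2s})$. So
the first term in (\ref{two}) is at least $\log M_s-o(1)$. It remains to
show that
\begin{equation}\label{taulow}
\tau(s)\ge2g_s1_{\{s<b/2\}}+c_1(s)+c_2(s)-o(1).
\end{equation}

If $s<b/2$ and $k_s=0$, take $i'=i''=N$ and use Lemma \ref{fiber}. Otherwise
choose $e$ and $i'$ as follows.
\begin{itemize}
\item If $s<b/2$ and $s\notin\cA_1$, then $k_s=1$ and $e_s^\perp$ has color
$1$. Take $e=e_s^\perp$ and $i'=N$.
\item If not, take for $i'$ a level attaining the maximum in $c_1(s)$. Take
$e=e_{i'}$ if $k_{i'}=1$. If $k_{i'}=2$, or there is no such level, take any
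$e$ of color $1$.
\end{itemize}
Similarly, take $i''=N$ if $s<b/2$ and $s\notin\cA_2$, and otherwise a level
attaining $c_2(s)$. If $c_j(s)=0$, we drop the corresponding term of
(\ref{two}).

The vector $e$ has color $1$. So it makes an angle at least $1/J$ with each
non-exceptional $e_i$ or $e_i^\perp$ of color $2$, and Lemmas \ref{sat} and
\ref{fiber} apply. If $s<b/2$ and $k_s=1$, exactly one of $i',i''$ is $N$,
and $\log M_s+\log F_s=2g_s+1$. If $s<b/2$ and $k_s=2$, then
$\log M_s=2g_s$. In all cases (\ref{taulow}) follows.
\end{proof}

\section{A lemma on sumsets}

In this section all sets consist of integers. We need two known results.

\begin{alphthm}[Mann \cite{Ma}; see {\cite[Chapter I]{HR}}]\label{mann}
Let $U,V$ be sets of non-negative integers containing $0$, and let
$0<\rho\le1$. If $\#(U\cap[1,m])+\#(V\cap[1,m])\ge\rho m$ for $1\le m\le w$,
then $\#((U+V)\cap[1,w])\ge\rho w$.
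\end{alphthm}

\begin{alphthm}[Green's removal lemma \cite{Gr}]\label{green}
To every $\eta>0$ there is a $\delta>0$ with the following property. If
$X_1,X_2,X_3\subset[0,2N]$ and $x_1+x_2=x_3$ has at most $\delta N^2$
solutions with $x_j\in X_j$, then all solutions can be destroyed by deleting
at most $\eta N$ elements from each set.
\end{alphthm}

\begin{lemma}\label{sum}
To every $0<\epsilon<1$ there is a $C_\epsilon$ such that the following
holds for $N\ge C_\epsilon$ and $L\le N$. Let $\cA\subset[0,L]$ have least
element $a$, and let $\cB\subset[0,2L-2]$. Then there is $\cI\subset\cA$
with $\#\cI\le C_\epsilon$ such that the set
\[
U=\big\{s\in\cA\cup(L,2L-a]:\ s+i\notin\cB+\{0,1,2\}
\text{ for all }i\in\cI,\ i\le s\big\}
\]
has the following properties.

{\rm (i)} For $0\le y\le L$,
$\;2\,\#(U\cap(y,L])\le\#((2y,2L]\setminus\cB)+O(\epsilon N)$.

{\rm (ii)} If $\epsilon<\gamma\le1$ and
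$\#(\cB\cap(y,2L])\ge\gamma(2L-y)-\epsilon^2N$ for $2a\le y\le2L$, then
\[
\#U\le(1-\gamma)(L-a)+O(\epsilon N).
\]
\end{lemma}

\begin{proof}
Let $\delta$ be small in terms of $\epsilon$. Start with $\cI=\{a\}$. As
long as adding some element of $\cA$ to $\cI$ removes at least $\delta N$
elements from $U$, add it. This stops after $O(1/\delta)$ steps. There are
then $O(\delta N^2)$ pairs $(i,s)\in\cA\times U$ with $i\le s$ and
$i+s\in\cB+\{0,1,2\}$. Since $U\cap[0,L]\subset\cA$, by symmetry the same
bound holds on $(U\cap[0,L])\times U$ without the condition $i\le s$.

Apply Theorem \ref{green} to each of $\cB$, $\cB+1$, $\cB+2$. After deleting
$O(\epsilon^2N)$ elements we obtain $U'\subset U$ and $\cB'\subset\cB$ such
that, with $V=U'\cap[0,L]$,
\begin{equation}\label{free}
(V+U')\cap(\cB'+\{0,1,2\})=\emptyset .
\end{equation}
Any finite set $V_1$ has $\#(V_1+V_1)\ge2\#V_1-1$. Taking
$V_1=V\cap(y,L]$ proves (i).

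For (ii), put $D=2L-\cB'$ and $W=2L-(U'\setminus V)\subset[a,L)$. By
(\ref{free}), $W$ is disjoint from $V+D-\{0,1,2\}$. Since $a\in\cI$, it is
also disjoint from $a+D$.

Let $d$ minimize $\#(D\cap[1,w])-(\gamma-\epsilon)w$ over
$0\le w\le2(L-a)$. The hypothesis gives $d=O(\epsilon N)$. We may assume
$d<L-a$, since otherwise (ii) is trivial. By minimality,
\[
\#(D\cap(d,d+w])\ge(\gamma-\epsilon)w\qquad(0\le w\le L-a).
\]
In particular $d+1\in D$.

Let $r^*\ge1$ be the least integer with $r^*\epsilon+\gamma-\epsilon\ge1$.
Put $y_0=a$ and $y_{r^*+1}=L$. For $1\le r\le r^*$, let $y_r$ minimize
$\#(V\cap(a,y])-r\epsilon y$ over $a\le y\le L$. The sequence $y_r$ is
non-decreasing. Put $w_r=y_{r+1}-y_r$. By minimality,
\[
\#(V\cap(y_r,y_r+w])\ge r\epsilon w\qquad(0\le w\le w_r),
\]
and $\#(V\cap(y_r,y_{r+1}])\le(r+1)\epsilon w_r$ for $r<r^*$.

If $r\ge1$ and $w_r>0$, then $y_r+1\in V$. So $W$ is disjoint from
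$(V\cup\{y_r\})+(D\cup\{d\})$. Theorem \ref{mann}, with origins $y_r$ and
$d$, gives
\[
\#\big(W\cap(y_r+d,y_{r+1}+d]\big)\le(1-r\epsilon-\gamma+\epsilon)_+\,w_r .
\]
For $r=0$ the same bound follows from $W\cap(a+D)=\emptyset$. For $r=r^*$
the right side is zero. Adding up,
\[
\#W+\#(V\cap[a,y_{r^*}])\le(1-\gamma)(y_{r^*}-a)+O(\epsilon N).
\]
Finally, (i) gives
$\#(V\cap(y_{r^*},L])\le(1-\gamma)(L-y_{r^*})+O(\epsilon N)$.
\end{proof}

\section{Proof of Proposition \ref{local}}

\subsection{Passing to the limit}
For $y\ge0$, put $L(y)=\min[N,i_1+\lfloor yN\rfloor]$. The numbers $g_i$ and
$\beta(i,s)$ are bounded. So along a subsequence of $J$ the following limits
exist, the last two uniformly in $y$:
\begin{gather*}
\ell=\lim\frac{N-i_1}N,\qquad a=\lim\frac{i_2-i_1}N,\qquad
h=\lim\frac{\log\#X-(\alpha+1)i_1}{2N},\\
G(y)=\lim\frac1{2N}\Big(2\sum_{i<L(y)}g_i-(\alpha-1)i_1\Big),\\
\Theta(y)=\lim\frac1{2N}\sum_{i_1<s\le2L(y)-i_1}\beta(i_1,s).
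\end{gather*}
The functions $G$ and $\Theta$ are Lipschitz on $[0,\ell]$. Both $\Theta$
and $\Theta-G$ are non-decreasing, the latter by (\ref{Bcount}) and Lemma
\ref{time}. Taking $b=2i_1$ and $s_0=i_1$ in (\ref{E2}) gives $G(0)\le0$.

Since $\Gamma\le(\alpha+1)/(\alpha-1)$, (\ref{false}) and Lemma
\ref{path}(iii) give $G(\ell)\ge\epsilon_0+h/\Gamma$. So we will have a
contradiction once we prove that
\begin{equation}\label{goal}
h\ge\Gamma G(\ell).
\end{equation}

For $0<\gamma\le1$, call $m\in[0,\ell]$ {\it $\gamma$-dense} if
$G(m)-G(y)\ge\gamma(m-y)$ for all $0\le y\le m$.

\begin{lemma}\label{limit}
Suppose $m\le y$, $m$ is $\gamma$-dense, and $y$ is $\gamma'$-dense. Put
$\Sigma=G(y)+(y+m+\gamma m)/2$. Then
\begin{equation}\label{A1}
h\ge\Sigma+\Theta(y)-\Theta(m).
\end{equation}
If also $m\ge y/2$, then
\begin{equation}\label{A2}
\alpha m+\Theta(y)-\Theta(m)\ge\Sigma+\frac{\gamma'}2(y-a)_+
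-\Big(y-m-\frac a2\Big)_+ .
\end{equation}
\end{lemma}

\begin{proof}
Let $b=2L(y)$, and fix a small $\epsilon$. Apply Lemma \ref{sum}(ii) to
$\cA_1$ with $L=L(m)$, and to $\cA_2$ with $L=L(y)$, truncating these sets
and $\cB$ to the required intervals. The hypothesis on $\cB$ holds for large
$J$ by (\ref{Bcount}). Let $\cI$ consist of the resulting levels and $i_1$.

By Lemma \ref{time}, $c_j(s)=1-o(1)$ for all $s\le2L-i_j$ outside the
corresponding set $U$, except possibly $s=L$. So, up to errors
$O(\epsilon N)$,
\begin{align*}
\sum_{s\le2L(m)-i_1}c_1(s)&\ge L(m)+\gamma\big(L(m)-i_1\big),\\
\sum_{s\le\max[b-i_2,b/2]}c_2(s)&\ge L(y)+\gamma'\big(L(y)-i_2\big)_+ .
\end{align*}
If a truncated $\cA_j$ is empty, these bounds hold by the definition of
$c_j$. Also $c_1(s)\ge\beta(i_1,s)$ for $2L(m)-i_1<s\le b-i_1$.

Insert these bounds in (\ref{E1}), divide by $2N$, and let $J\to\infty$ and
then $\epsilon\to0$. This gives (\ref{A1}).

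For (\ref{A2}), use (\ref{E2}) with $s_0=2L(m)-i_1$, which is at least $b/2$
up to rounding. Restricting the sum of $c_2$ to $s<s_0$ loses at most
$(b-i_2-s_0)_++O(1)$. This produces the last term of (\ref{A2}).
\end{proof}

\subsection{The regime $1<\alpha\le2$}
Put $\kappa=2(\alpha-1)/3\in(0,2/3]$. Then $\alpha=1+3\kappa/2$ and
$\Gamma=\alpha/\kappa$.

{\it Step 1: an upper bound for $G$.} Let $\psi(y)=(y-a)^2/(4y-2a)$ for
$y>a$, and $\psi(y)=0$ for $y\le a$. We claim that
\begin{equation}\label{barrier}
G(y)\le\Psi(y):=\kappa\big(y-\psi(y)\big).
\end{equation}
The function $\Psi$ is concave, $3\kappa/4\le\Psi'\le\kappa$, and
\[
\Psi(y)+\tfrac12\Psi'(y)\big(y+(y-a)_+\big)=(\alpha-1)y .
\]
Suppose $G-\Psi$ has a positive maximum at $m$. Then $m>0$, and $m$ is
$\Psi'(m)$-dense. Now (\ref{A2}) with $y=m$ gives $G(m)\le\Psi(m)$, a
contradiction.

{\it Step 2: removing the largest scales.} Let $\gamma_0=\kappa/(2-\kappa)$,
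so that $1/(2\gamma_0)=\Gamma-2$. For small $\eta>0$, let $y_1$ maximize
$G(y)-\eta y$ on $[0,\ell]$. Let $y_0$ maximize $G(y)-\gamma_0y$ on
$[0,y_1]$. Then $y_1$ is $\eta$-dense, $y_0$ is $\gamma_0$-dense, and
\[
G(\ell)\le G(y_1)+\eta,\qquad G(y_1)-G(y_0)\le\gamma_0(y_1-y_0).
\]
For a $\gamma$-dense point $m\le y_0$, put
\[
\Delta=G(y_0)+\frac{y_0+m+\gamma m}2+\Theta(y_0)-\Theta(m)-\Gamma G(y_0).
\]
By (\ref{A1}) with $y=y_1$, and the monotonicity of $\Theta-G$,
\[
h\ge\Delta+\Gamma G(y_0)+\frac{y_1-y_0}2+2\big(G(y_1)-G(y_0)\big)
\ge\Delta+\Gamma G(y_1).
\]
Since $\eta$ is arbitrary, (\ref{goal}) follows if we can find $m$ and
$\gamma$ with $\Delta\ge0$.

If $y_0=0$, then $\Delta=(1-\Gamma)G(0)\ge0$. Otherwise we use homogeneity
to rescale $y$, $a$, $G$ and $\Theta$ so that $y_0=1$. Write
$G(1)=\kappa(1-\rho)$. By (\ref{barrier}), $\rho\ge\psi(1)\ge0$.

The choice $m=1$, $\gamma=\gamma_0$ gives
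$\Delta=(1+\kappa/2)\rho-(\kappa-\gamma_0)/2$. So we are done unless
\begin{equation}\label{small}
\rho<\frac{\kappa(1-\kappa)}{4-\kappa^2}
\le\min\Big[\frac\kappa4,\frac8{117}\Big].
\end{equation}
The bound by $8/117$ holds because $109\kappa^2-117\kappa+32$ has negative
discriminant. Assume (\ref{small}). As a function of $a$, $\psi(1)$ is
non-increasing and equals $8/117$ at $a=5/9$. Hence $a>5/9$.

{\it Step 3: an intermediate scale.} Put
\[
\lambda_0=\frac{5+4\kappa}{18}<\frac12,\qquad
\lambda_1=\frac{5+2\kappa}{18},\qquad\nu=1-\frac\kappa2\ge\kappa .
\]
Let $\widehat G$ be the least concave majorant of $G$ on $[0,1]$. By
(\ref{barrier}), $\widehat G(y)\le\kappa y$. Let $m$ be the least point of
$[1-\lambda_0,1]$ at which $\widehat G=G$. Let $\gamma$ be the smaller of
$\kappa$ and the left derivative of $\widehat G$ at $m$. Then
$\gamma\ge\gamma_0$, and $m$ is $\gamma$-dense. Write
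\[
\lambda=1-m,\qquad\gamma=\kappa(1-u),\qquad G(m)=\kappa(m-d).
\]
The function $\widehat G$ is concave, and is linear on $[1-\lambda_0,m]$.
Therefore
\begin{equation}\label{concave}
u\ge0,\qquad d\ge u(\lambda_0-\lambda),\qquad\rho\ge u\lambda_0 .
\end{equation}

We have two lower bounds for $\Theta(1)-\Theta(m)$. The first is
$G(1)-G(m)$, and it gives
\begin{equation}\label{D0}
\Delta\ge\nu\rho+\kappa d-\frac{(1-\kappa)\lambda}2-\frac{\kappa um}2 .
\end{equation}
The second is (\ref{A2}) with $y=1$ and $\gamma'=\gamma_0$. Since $a>5/9$
and $\gamma_0\ge\kappa/2$, we have
$(\lambda-a/2)_+-\gamma_0(1-a)_+/2\le(\lambda-\lambda_1)_+$. So
\begin{equation}\label{D1}
\Delta\ge\nu\rho+\frac{\kappa\lambda}2-\kappa um-(\lambda-\lambda_1)_+ .
\end{equation}

Suppose $\lambda\le\lambda_1$. Add $\kappa$ times (\ref{D0}) to $1-\kappa$
times (\ref{D1}), and use (\ref{concave}):
\[
\Delta\ge\nu\rho+\kappa^2d-\kappa\nu um
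\ge u\big((\nu+\kappa^2)\lambda_0-\kappa\nu+\kappa(\nu-\kappa)\lambda\big).
\]
This is non-negative, because $8\kappa^3\ge6\kappa-2$ and so
\[
36\big((\nu+\kappa^2)\lambda_0-\kappa\nu\big)
=10-33\kappa+24\kappa^2+8\kappa^3\ge8-27\kappa+24\kappa^2>0 .
\]

Suppose instead $\lambda_1<\lambda\le\lambda_0$. By (\ref{D1}) and
(\ref{concave}),
\[
\Delta\ge\frac{\kappa\lambda}2-(\lambda-\lambda_1)
+\rho\Big(\nu-\frac{\kappa(1-\lambda)}{\lambda_0}\Big).
\]
By (\ref{small}) the right side decreases in $\lambda$, so we may set
$\lambda=\lambda_0$ in it. We have $\kappa/\lambda_0\le1+\kappa$, since
$(1-\kappa)(5-4\kappa)\ge0$. With $\rho\le\kappa/4$, we get
\[
\Delta\ge\frac{\kappa(1+4\kappa)}{36}-\frac{\kappa\rho}2
\ge\frac{\kappa(2-\kappa)}{72}>0 .
\]
This proves (\ref{goal}) for $1<\alpha\le2$.

\subsection{The regime $2<\alpha\le3$}
Here $\Gamma=(\alpha+1)/(\alpha-1)\in[2,3)$. Put
\[
\Sigma=\frac{a+3G(a)}2,\qquad\vartheta=\Theta(a)-\Theta(a/2)\ge0 .
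\]
Apply Lemma \ref{sum}(i) to $\cA_1$ with $L=i_2$, and add $i_1$ and $i_2$ to
$\cI$. By (\ref{Bcount}) and $G(0)\le0$, for every $b\ge2i_2$,
\[
\sum_{s<i_2}\big(c_1(s)+c_2(s)\big)\ge2i_2-N\big(a-G(a)\big)-O(\epsilon N).
\]
So (\ref{E2}), with $b=2i_2$ and $s_0=i_2$, gives
$\vartheta\ge\Sigma-\alpha a/2$.

For $i_2\le s\le b-i_j$ we have $c_j(s)\ge\beta(i_j,s)$, unless $\cA_j$ is
empty, in which case this range has at most one point. So (\ref{E1}),
(\ref{Bcount}) and Lemma \ref{time} give
\[
h\ge\Sigma+\vartheta+3\big(G(y)-G(a)\big)\qquad(a\le y\le\ell).
\]
Take $y=\ell$ if $G(\ell)\ge G(a)$, and $y=a$ otherwise. It remains to check
that $\Sigma+\vartheta\ge\Gamma G(a)$. This is clear if $G(a)\le0$. If
$G(a)>0$, then
\[
\Sigma+\vartheta\ge\Sigma+\frac{\Sigma-\alpha a/2}{\alpha-1}
=\frac{3\alpha}{2(\alpha-1)}G(a)\ge\Gamma G(a).
\]
This proves (\ref{goal}) in the remaining regime. Proposition \ref{local},
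and with it Theorem \ref{thm1}, follows. \qed

\section{Proof of Theorem \ref{thm2}}

By Theorem \ref{thm1}, we only need to show that (\ref{main}) implies
$q\ge q(\alpha)$.

For any $S$ and $\alpha$, take $m$ points $z_j$ whose mutual distances grow
sufficiently fast. Let $f(\xi)=\sum_je^{2\pi iz_j\cdot\xi}$, and let $H$ be
the characteristic function of the union of small balls of fixed radius
about the $z_j$. Then $A_\alpha(H)\lesssim1$, $\|f\|_2\sim m^{1/2}$, and
$|Ef|\gtrsim1$ on the balls. Hence $q\ge2$.

For any $S$ and $\alpha\ge1$, Knapp's example gives $f$ with $\|f\|_2=1$ and
$|Ef|\gtrsim R^{-1/2}$ on a tube $T$ of length $R$ and width $R^{1/2}$. The
weight $H=R^{(\alpha-3)/2}1_T$ has $A_\alpha(H)\lesssim1$ and integral
$\sim R^{(\alpha+1)/2}$. Hence $q\ge\alpha+1$.

Finally, let $S$ be the paraboloid and $1\le\alpha\le2$. We recall Du's
example \cite{Du}. Let $m$ be a large integer, $R=m^{6/(5-2\alpha)}\ge m^2$,
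and $c_0$ a small constant. Let $f$ be the characteristic function of the
part of $S$ above
\[
\{|\xi_1|\le c_0R^{-1/2},\ |\xi_2|\le1/2,\
\operatorname{dist}(\xi_2,m^{-1}\Z)\le c_0R^{-1}\},
\]
and let $H$ be the characteristic function of
\[
\{x\in B(0,R):|x_1|\le R^{1/2},\ \operatorname{dist}(x_2,m\Z)\le c_0,\
\operatorname{dist}(x_3,m^2\Z)\le c_0\}.
\]
The integral of $H$ over a ball of radius $1\le r\le R$ is at most a
constant times $\min[r,R^{1/2}](1+r/m)(1+r/m^2)$. This is $O(r^\alpha)$ at
$r=1$, $r=R^{1/2}$ and $r=R$, and hence in between by logarithmic convexity.
So $A_\alpha(H)\lesssim1$, while $\int H\sim R^{5/2}m^{-3}=R^\alpha$.

On the supports of $f$ and $H$, the phase is within $O(c_0)$ of an integer.
Thus on the support of $H$,
\[
|Ef|\gtrsim(mR^{-3/2})^{1/2}\|f\|_2=R^{-(\alpha+2)/6}\|f\|_2 .
\]
Letting $m\to\infty$ gives $q\ge6\alpha/(\alpha+2)$. The same example shows
that the power of $R$ in Corollary \ref{cor} is sharp for the paraboloid.
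\qed

\begin{thebibliography}{99}

\bibitem{Bo} J. Bourgain, {\it Besicovitch type maximal operators and
applications to Fourier analysis}, Geom. Funct. Anal. {\bf 1} (1991),
147--187.

\bibitem{Du} X. Du, {\it Upper bounds for Fourier decay rates of fractal
measures}, J. Lond. Math. Soc. (2) {\bf 102} (2020), 1318--1336.

\bibitem{DuICM} X. Du, {\it Weighted Fourier extension estimates and
applications}, Proc. Int. Cong. Math. 2022, Vol. 4, 3190--3201.

\bibitem{DGL} X. Du, L. Guth and X. Li, {\it A sharp Schr\"odinger maximal
estimate in $\R^2$}, Ann. of Math. (2) {\bf 186} (2017), 607--640.

\bibitem{DGOWWZ} X. Du, L. Guth, Y. Ou, H. Wang, B. Wilson and R. Zhang,
{\it Weighted restriction estimates and application to Falconer distance set
problem}, Amer. J. Math. {\bf 143} (2021), 175--211.

\bibitem{DZ} X. Du and R. Zhang, {\it Sharp $L^2$ estimates of the
Schr\"odinger maximal function in higher dimensions}, Ann. of Math. (2)
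{\bf 189} (2019), 837--861.

\bibitem{EK} M. Einsiedler and A. Katok, {\it Invariant measures on
$G/\Gamma$ for split simple Lie groups}, Comm. Pure Appl. Math. {\bf 56}
(2003), 1184--1221.

\bibitem{Gr} B. Green, {\it A Szemer\'edi-type regularity lemma in abelian
groups, with applications}, Geom. Funct. Anal. {\bf 15} (2005), 340--376.

\bibitem{HR} H. Halberstam and K. F. Roth, {\it Sequences}, 2nd ed.,
Springer, New York, 1983.

\bibitem{Ho} M. Hochman, {\it On self-similar sets with overlaps and inverse
theorems for entropy}, Ann. of Math. (2) {\bf 180} (2014), 773--822.

\bibitem{Ma} H. B. Mann, {\it A proof of the fundamental theorem on the
density of sums of sets of positive integers}, Ann. of Math. (2) {\bf 43}
(1942), 523--527.

\bibitem{RW} K. Ren and H. Wang, {\it Furstenberg sets estimate in the
plane}, arXiv:2308.08819.

\bibitem{Sh} B. Shayya, {\it Fourier restriction in low fractal dimensions},
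arXiv:1905.09513.

\bibitem{To} P. A. Tomas, {\it A restriction theorem for the Fourier
transform}, Bull. Amer. Math. Soc. {\bf 81} (1975), 477--478.

\bibitem{ZZ} Yingyu Zhao and Yunhao Zhao, {\it Sharp Fourier decay of
fractal measures on the paraboloid in $\R^3$}, arXiv:2612.20943.

\end{thebibliography}

\end{document}
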